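\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Bilipschitz embeddings of doubling metric spaces into Banach spaces with prescribed type and cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\sc Abstract:} Doubling metric spaces, such as the Laakso
space and the Heisenberg group, can fail to embed into any
superreflexive space or any space with the Radon-Nikod\'ym property.
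We show that type and cotype present no such obstacle. If
$1<p\le2\le q<\infty$ and $p<q$, then every doubling metric space
admits a bilipschitz embedding into a Banach space of type $p$ and
cotype $q$, with distortion depending only on the doubling constant.
The range of exponents is sharp. Consequently type and cotype, unlike
superreflexivity, have no uniformly doubling test-spaces.\medskip

\noindent{\bf 2020 Mathematics Subject Classification:} 46B85
(primary), 30L05, 46B07, 46B22 (secondary).

\section{Introduction}

Several classes of Banach spaces can be recognized by the metric
spaces which do not embed into them. Finite diamonds do this for
superreflexivity \cite{JS09}, and the infinite diamond does it for the
Radon-Nikod\'ym property (RNP) of dual spaces \cite{Ost14a}.
Ostrovskii \cite{Ost14b} showed that characterizations of the second
kind lead to characterizations of the first kind. Hamming cubes and
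$\ell_\infty$-grids play the same role for nontrivial type
\cite{BMW86} and finite cotype \cite{MN08}. We ask how much of this
can be done with metric spaces of bounded dimension.

A metric space is called {\it $D$-doubling} if each ball can be
covered by $D$ balls of half the radius, and {\it doubling} if this
holds for some integer $D$. A family of metric spaces is a set of
{\it test-spaces} for a class $\mathcal P$ if the Banach spaces into
which it embeds with uniformly bounded distortions are exactly those
outside $\mathcal P$. Doubling spaces do detect superreflexivity, and
they can obstruct the RNP.

\begin{theorem}[\cite{JS09}]\label{T:JS}
The Laakso graphs, which are uniformly doubling \cite{LP01}, form a
set of test-spaces for superreflexivity.
\end{theorem}

\begin{theorem}[\cite{CK06,LN06}]\label{T:Heis}
The Heisenberg group with its Carnot-Carath\'eodory metric, which is
doubling, admits no bilipschitz embedding into a Banach space with the
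{\rm RNP}.
\end{theorem}

The Heisenberg group does not embed into $L_1$ either \cite{CK10}, and
even a doubling subset of $\ell_2$ need not embed into a
finite-dimensional space \cite{OAI26}. The known general embedding
theorems for doubling spaces therefore give something up. Assouad's
theorem \cite{Ass83} replaces the metric $d$ by $d^{\theta}$ with
$\theta<1$. The theorem of Gupta, Krauthgamer and Lee \cite{GKL03}
embeds an $n$-point doubling space into $\ell_q$, $q\ge2$, with
distortion of order $(\log n)^{1/q}$, and this order cannot be
improved \cite{MN13}.

Theorems \ref{T:JS} and \ref{T:Heis} leave one natural class of
targets. James \cite{Jam78} and Pisier and Xu \cite{PX87} constructed
nonreflexive spaces of type $2$. In \cite[Remark 1.6]{Ost14b} type and
cotype are used to show that a Banach space whose finite subsets embed
uniformly into all non-superreflexive spaces is isomorphic to a
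Hilbert space. Can type or cotype exclude a doubling space in the same
way? Our main result says that they cannot.

\begin{theorem}\label{T:Main}
Let $1<p\le2\le q<\infty$ with $p<q$, and let $D\in\mathbb N$. There
is a Banach space $X$ of type $p$ and cotype $q$ into which every
$D$-doubling metric space admits a bilipschitz embedding. The
distortion is bounded by a constant depending only on $D$.
\end{theorem}

Thus $X$ may have type $2$ and cotype $2+\ep$, or type $2-\ep$ and
cotype $2$. The case $p=q=2$ is impossible by Kwapie\'n's theorem
\cite{Kwa72} and Theorem \ref{T:JS}. The survey \cite{Ost14c} points
out the problem of describing the metric spaces which embed into some
member of a given class of Banach spaces. For the classes in Theorem
\ref{T:Main} and for doubling spaces, the answer is that all of them
do. The following consequences are immediate.

\begin{corollary}\label{C:Test}
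No uniformly doubling family of metric spaces is a set of test-spaces
for type $p\in(1,2]$, for cotype $q\in[2,\infty)$, for nontrivial
type, or for finite cotype.
\end{corollary}

\begin{corollary}\label{C:Groups}
For $p$ and $q$ as in Theorem \ref{T:Main}, each Carnot group and each
finitely generated nilpotent group with a word metric admits a
bilipschitz embedding into a Banach space of type $p$ and cotype $q$.
\end{corollary}

\begin{remark}
For Laakso graphs, embeddability into a space of type $2$ follows from
\cite{JS09} and \cite{Jam78}, because they embed into {\it every}
non-superreflexive space. By \cite{CK10} this route is closed for the
Heisenberg group. We are not aware of an earlier bilipschitz embedding
of that group into any space of finite cotype.
\end{remark}

\begin{remark}
Our constants are very large, and the type and cotype constants of $X$
depend on $D$. We do not know whether one space $X$ can serve for all
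$D$, or whether `doubling' can be replaced by `of finite Nagata
dimension'.
\end{remark}

Theorem \ref{T:Main} is derived in Section \ref{S:Main} from two
results. The first is the main step. It says that the usual tent
functions, taken at all scales simultaneously, can be perturbed so
that on any small set the coarser ones span a space of bounded
dimension. Balls $B(z,r)$ are closed, and a set is {\it $r$-separated}
if its distinct points are at distance greater than $r$.

\begin{theorem}\label{T:Bumps}
For each $D$ there are $m\in\mathbb N$, $K\ge1$ and
$\tau_0\in(0,10^{-6}]$ with the following property. Let $M$ be a
finite $D$-doubling space, let $0<\tau\le\tau_0$ and
$r_k=r_0\tau^k$, and let $Z_k\subset M$ be $100r_k$-separated for
$1\le k\le n$. Then there are $K$-Lipschitz functions
$\varphi_{(k,z)}:M\to\R$, $z\in Z_k$, such that:
\begin{enumerate}
\item[{\rm(i)}] $\varphi_{(k,z)}$ vanishes outside $B(z,2r_k)$ and
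differs from $(r_k-d(\cdot,z))_+$ by at most $r_k/100$.
\item[{\rm(ii)}] If $\diam E\le r_k$, then the restrictions to $E$ of
all $\varphi_{(l,z)}$ with $l\le k$ span a space of dimension at most
$m+1$.
\end{enumerate}
\end{theorem}

The second result turns this bound on dimension into type and cotype.

\begin{definition}
Let $\T$ be a finite tree with root $o$, ordered so that ancestors are
smaller. A {\it segment} is a set $(A,R]=\{Q:A<Q\le R\}$ with $A<R$.
We call $A$ and $R$ its {\it ends}. A {\it system of rank $m$} assigns
to each segment $s$ a subspace $W_s\subset\R^s$ of dimension at most
$m$, so that $W_s=\R^s$ for one-point segments, and restriction maps
$W_s$ into $W_{s'}$ whenever $s'\subset s$. We extend elements of
$W_s$ by zero.
\end{definition}

\begin{proposition}\label{P:Tree}
Let $p,q$ be as in Theorem \ref{T:Main}. For each system of rank $m$
there is a norm on $\R^{\T\setminus\{o\}}$, with type $p$ and cotype
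$q$ constants bounded in terms of $m,p,q$ only, such that
\[\|x\|\ge\tfrac12\|x\|_\infty\ \hbox{ for all }x,\qquad
\|x\|\le\|x\|_\infty\ \hbox{ for all }x\in\textstyle\bigcup_sW_s.\]
\end{proposition}

This norm is modelled on the interpolation spaces of Pisier and Xu
\cite{PX87} and on the James tree space \cite{Jam74}. The idea of
estimating a random sum through partitions adapted to the summands
also goes back to \cite{PX87}. Section \ref{S:Main} uses the coloured
nets of Assouad \cite{Ass83} and a tree of nets as in Christ
\cite{Chr90}. For background, including the standard facts about type,
cotype and ultrapowers which we use, see \cite{BL00,Ost13,Pis16}.

\section{Proof of Theorem \ref{T:Bumps}}

A {\it site} of {\it level} $k$ is a pair $Q=(k,z)$ with $z\in Z_k$.
We write $B_Q=B(z,10r_k)$. These balls are disjoint for distinct sites
of the same level. The Lipschitz constant of $f$ on $E$ is denoted
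$\Lip(f;E)$. For $e=(x,y)\in M\times M$, where $x=y$ is allowed, we
put $|e|=d(x,y)$ and $\Delta_ef=f(y)-f(x)$. We take
\[m=400^{D^9}+1,\qquad K=10^m,\qquad\tau_0=10^{-6}K^{-2}.\]

\begin{lemma}\label{L:Pigeon}
Among any $m$ functions which are $2$-Lipschitz on $B(z,10r)$ there
are two whose difference is within $r/3$ of a constant on this ball.
\end{lemma}

\begin{proof}
Normalize the functions to vanish at $z$. The ball has an $r/20$-net
with at most $D^9$ points. Divide $[-20r,20r]$ into $400$ intervals of
length $r/10$. Two of the functions take values in the same interval
at each point of the net. They differ by at most $r/10+4r/20<r/3$.
\end{proof}

The plan is to make two functions which are close on $B_Q$ agree
exactly near the centre of $B_Q$. One function may have to be changed
at arbitrarily many levels, and an ordinary cutoff could increase its
Lipschitz constant each time. We avoid this by writing its increments
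as a part $v$, taken from functions which are already finished, plus a
remainder of size $\beta$. Each change in $v$ will be paid for by a
proportional decrease of $\beta$.

\subsection*{Modification of one function}

Let $\psi(a)$ be $0$ for $a\le-\frac12$, $\frac12(a+\frac12)^2$ for
$|a|\le\frac12$, and $a$ for $a\ge\frac12$. Then $\psi'$ is
nonnegative, nondecreasing and $1$-Lipschitz, and
$\psi(a)-\psi(-a)=a$. For $|u|\le\frac12$ and $c\ge0$ put
\[\Phi(u,c)=\psi(u-c)-\psi(-u-c).\]
We have $\Phi(u,0)=u$ and $|\Phi|\le\frac12$. Both $\Phi$ and
$\partial_u\Phi$ vanish for $c\ge1$. The derivative $\partial_u\Phi$
is $2$-Lipschitz in each variable, and
\begin{equation}\label{E:Phi}
|\partial_c\Phi|\le\partial_u\Phi\le1.
\end{equation}

Fix $L\in[1,K]$, a level $k_0$ and a $1$-Lipschitz function
$\varphi^{k_0}$ on $M$. We describe steps $k=k_0+1,\dots,n$ which
produce functions $\varphi^k$. For each pair $e$ with $|e|\le r_k$
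they also produce a function $v_e^k$ on $M$ and a number
$\beta_e^k>0$. We start with $v_e^{k_0}=0$ and $\beta_e^{k_0}=1$, and
maintain the following two conditions, which are clear for $k=k_0$.
\begin{itemize}
\item[$(a_k)$] $|\Delta_e(\varphi^k-v_e^k)|\le\beta_e^k|e|$.
\item[$(b_k)$] If $\diam E\le r_k$ and $e,e'\in E\times E$, then both
$|\beta_e^k-\beta_{e'}^k|$ and $\Lip(v_e^k-v_{e'}^k;E)$ are at most
$60L^2\beta_e^k\,(\diam E)/r_k$.
\end{itemize}

Suppose that they hold for $k-1$. For a site $Q=(k,z)$ let
\[v_Q=v^{k-1}_{(z,z)},\qquad\beta_Q=\beta^{k-1}_{(z,z)},\qquad
g_Q=(\varphi^{k-1}-v_Q)/\beta_Q.\]
Since $\diam B_Q\le20\tau r_{k-1}$, condition $(b_{k-1})$ gives
\begin{equation}\label{E:Slow}
|\beta_e^{k-1}-\beta_Q|\le\frac{\beta_Q}{100},\quad
\Lip(v_e^{k-1}-v_Q;B_Q)\le\frac{\beta_Q}{100}\qquad(e\in B_Q\times B_Q).
\end{equation}
Together with $(a_{k-1})$ this shows that $g_Q$ is $2$-Lipschitz on
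$B_Q$. It is essential that this bound does not depend on $L$.

A function $f$ on $M$ is called a {\it template at $Q$} if
\[\Lip(f;B_Q)\le L\quad\hbox{ and }\quad|g_Q-f|\le r_k/2\ \hbox{ on }B_Q.\]
In step $k$ we choose some sites of level $k$, possibly none, and a
template $f$ at each of them. For the moment the choices are
arbitrary. For a chosen site $Q=(k,z)$ let $w_Q=v_Q+\beta_Qf$, and
define on $B_Q$
\[u=\frac{g_Q-f}{r_k},\qquad
c=\frac14\Big(\frac{d(\cdot,z)}{r_k}-3\Big)_+,\qquad
\varphi^k=\varphi^{k-1}-\beta_Qr_k\Phi(u,c).\]
Elsewhere let $\varphi^k=\varphi^{k-1}$. Nothing changes on
$B_Q\setminus B(z,7r_k)$, and
\begin{equation}\label{E:Core}
\varphi^k=w_Q\ \hbox{ on }B(z,3r_k).
\end{equation}

Let $e=(x,y)$ with $|e|\le r_k$. If $x,y\in B_Q$ for a chosen $Q$, let
$\theta_e\in[0,1]$ be the mean value of $\partial_u\Phi$ on the line
segment joining $(u(x),c(x))$ and $(u(y),c(y))$, and put
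\[v_e^k=(1-\theta_e)v_e^{k-1}+\theta_ew_Q,\qquad
\beta_e^k=(1-\theta_e)\beta_e^{k-1}+\theta_e\beta_Q/4.\]
Otherwise put $\theta_e=0$, $v_e^k=v_e^{k-1}$ and
$\beta_e^k=\beta_e^{k-1}$. Note that $v_e^k$ and $w_Q$ are linear
combinations of the templates used so far.

\begin{lemma}\label{L:One}
Conditions $(a_k)$ and $(b_k)$ hold for all $k$. The final function
$\varphi=\varphi^n$ is $10L$-Lipschitz, and
$|\varphi-\varphi^{k_0}|\le r_{k_0}/100$. If a site $Q$ of level
$k>k_0$ was not chosen, then $f_Q=(\varphi-v_Q)/\beta_Q$ satisfies
\begin{equation}\label{E:Witness}
\Lip(f_Q;B_Q)\le10L\quad\hbox{ and }\quad
|f_Q-g_Q|\le r_k/100\ \hbox{ on }B_Q.
\end{equation}
\end{lemma}

\begin{proof}
Let $|e|\le r_k$. If $e$ does not lie in the ball of a chosen site,
then $\varphi^k=\varphi^{k-1}$ at both of its points, and $(a_k)$ is
inherited. Suppose that $e$ lies in $B_Q$ for a chosen $Q$. Since
$\beta_Qr_ku=\varphi^{k-1}-w_Q$, inequality \eqref{E:Phi} gives
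\[\Delta_e\varphi^k=(1-\theta_e)\Delta_e\varphi^{k-1}
+\theta_e\Delta_ew_Q-\sigma\beta_Qr_k\Delta_ec
\quad\hbox{ with }|\sigma|\le\theta_e.\]
As $r_k|\Delta_ec|\le|e|/4$, we get $(a_k)$. For such $e$ we also get
from \eqref{E:Slow} that
\begin{equation}\label{E:Step}
\frac{\beta_Q}4\le\beta_e^k\le\beta_e^{k-1}-\frac{\theta_e\beta_Q}2,
\qquad\Lip(w_Q-v_e^{k-1};B_Q)\le2L\beta_Q.
\end{equation}

To check $(b_k)$, let $\delta=(\diam E)/r_k\le1$. If $E$ is not
contained in the ball of a chosen site, it misses $B(z,7r_k)$ for
every chosen $(k,z)$. Then $\theta_e=0$ on $E\times E$, and $(b_k)$
follows from $(b_{k-1})$. Let $E\subset B_Q$ with $Q$ chosen. Since
$\Lip(u;B_Q)\le3L/r_k$ and $\Lip(c;B_Q)\le1/(4r_k)$, we have
$|\theta_e-\theta_{e'}|\le7L\delta$. Now
\[v_e^k-v_{e'}^k=(1-\theta_e)(v_e^{k-1}-v_{e'}^{k-1})
+(\theta_e-\theta_{e'})(w_Q-v_{e'}^{k-1}).\]
On $E$ the first term has Lipschitz constant at most
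$60L^2\beta_e^{k-1}\tau\delta\le\beta_Q\delta$, and the second at most
$14L^2\beta_Q\delta$. By \eqref{E:Step} the sum is at most
$60L^2\beta_e^k\delta$. The same computation, with $\beta_Q/4$ in
place of $w_Q$, estimates $\beta_e^k-\beta_{e'}^k$. This proves
$(b_k)$.

By \eqref{E:Step}, $\beta_e^k$ does not increase with $k$. By
\eqref{E:Slow}, step $l$ changes the value at $x$ by at most
$\beta^{l-1}_{(x,x)}r_l$. Hence
\begin{equation}\label{E:Tail}
|\varphi(x)-\varphi^k(x)|\le2\beta^k_{(x,x)}r_{k+1}.
\end{equation}
The two parts of \eqref{E:Step} also give, whenever $|e|\le r_i$,
\begin{equation}\label{E:Pay}
|\Delta_e(v_e^i-v_e^{i-1})|\le4L(\beta_e^{i-1}-\beta_e^i)|e|.
\end{equation}

Let $e=(x,y)$ with $|e|\le r_k$, and let $b$ be the largest of
$\beta_e^k$, $\beta^k_{(x,x)}$ and $\beta^k_{(y,y)}$. Take the largest
$l\le n$ with $|e|\le r_l$. Summing \eqref{E:Pay} over $k<i\le l$ and
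using $(a_l)$, we get $|\Delta_e(\varphi^l-v_e^k)|\le4Lb|e|$. Either
$l=n$ or $r_{l+1}<|e|$, so \eqref{E:Tail} gives
$|\Delta_e(\varphi-\varphi^l)|\le4b|e|$. Therefore
\begin{equation}\label{E:Final}
|\Delta_e(\varphi-v_e^k)|\le8Lb|e|.
\end{equation}

For $k=k_0$, estimate \eqref{E:Tail} gives the stated bound for
$\varphi-\varphi^{k_0}$. This bound controls $\Delta_e\varphi$ when
$|e|>r_{k_0}$, and \eqref{E:Final} controls it when $|e|\le r_{k_0}$.
So $\varphi$ is $10L$-Lipschitz.

Finally, let $Q$ be a site of level $k>k_0$ which was not chosen.
Applying \eqref{E:Final} with $k-1$ in place of $k$, and then
\eqref{E:Slow}, we get $\Lip(f_Q;B_Q)\le8.08L+0.01\le10L$. Since
$\varphi^k=\varphi^{k-1}$ on $B_Q$, the second part of
\eqref{E:Witness} follows from \eqref{E:Tail} and \eqref{E:Slow}.
\end{proof}

\subsection*{Construction of all the functions}

We work in rounds $j=1,\dots,m$. In each round some of the remaining
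sites are {\it accepted}, and their functions $\varphi_P$ are
constructed completely. The other remaining sites are {\it rejected}
and pass to the next round. Let $V_j(k)$ be the linear span of the
constants and of those $\varphi_P$ for which $P$ has level at most $k$
and was accepted in one of the first $j$ rounds. In particular,
$V_0(k)$ consists of constants.

If a site $Q$ of level $k$ is rejected in round $j$, that round will
supply functions $g_Q^j$ and $f_Q^j\in V_j(k-1)$ such that
\begin{equation}\label{E:Reject}
\Lip(g_Q^j;B_Q)\le2,\quad\Lip(f_Q^j;B_Q)\le10^j,\quad
|f_Q^j-g_Q^j|\le r_k/100\ \hbox{ on }B_Q.
\end{equation}

In round $j$ we go through the levels $k=1,\dots,n$. When $P=(k,z)$ is
accepted, we put $\varphi_P^k=(r_k-d(\cdot,z))_+$ and begin to modify
this function as above, with $k_0=k$ and $L=10^{j-1}$.

Let $Q$ be a remaining site of level $k$. Consider the sites $P$ of
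smaller levels accepted in the present round. We call $P$ {\it active
at $Q$} if $\varphi_P^{k-1}$ does not agree on $B_Q$ with any element
of $V_{j-1}(k-1)$. Lemma \ref{L:Unique} below, applied with $k-1$ in
place of $k$, shows that at most one $P$ is active at $Q$. There are
three cases.

\begin{enumerate}
\item No site is active at $Q$. We accept $Q$.
\item $P$ is active at $Q$, and for some $i<j$ and $a\in\R$ the
function $f_Q^i+a$ is a template at $Q$ for $\varphi_P^{k-1}$. We
choose $Q$ and this template in step $k$ of the modification of
$\varphi_P$, and we accept $Q$.
\item $P$ is active at $Q$, and there is no such template. We reject
$Q$. We let $g_Q^j$ and, at the end of the round, $f_Q^j$ be the
functions $g_Q$ and $f_Q$ of Lemma \ref{L:One} associated with
$\varphi_P$.
\end{enumerate}
No other modifications are made. All templates used up to step $k$
belong to $V_{j-1}(k-1)$. Hence $w_Q\in V_{j-1}(k-1)$ in the second
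case. In the third case $f_Q^j\in V_j(k-1)$, and \eqref{E:Reject}
holds by Lemma \ref{L:One}.

\begin{lemma}\label{L:Unique}
Suppose that round $j$ has been carried out through level $l$. For
each $P=(k,z)$ accepted in it so far, $\varphi_P^l$ vanishes outside
$B(z,1.1r_k)$. If $k\le l$ and $\diam E\le r_k$, then for all but at
most one of the sites $P$ of level at most $k$ accepted in this round,
$\varphi_P^l$ agrees on $E$ with an element of $V_{j-1}(k)$.
\end{lemma}

\begin{proof}
Suppose that $\varphi_P^k$ agrees with some $v\in V_{j-1}(k)$ on a set
$U$. At a later step $i$, the site $P$ is not active at any $Q$ whose
ball lies in the current set of agreement. So this set can lose only
points within distance $20r_i$ of its complement. Since
$\sum_{i>k}20r_i<r_k/20$, the agreement persists at each $x$ with
$B(x,r_k/20)\subset U$. Taking $v=0$ we get the first statement.

Let $P'=(k',z')$ be accepted in this round, and let $P$ be accepted in
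it at a smaller level. On $B(z',3r_{k'})$ the function
$\varphi_P^{k'}$ agrees with an element of $V_{j-1}(k'-1)$. This
follows from \eqref{E:Core} if $P$ is active at $P'$, and from the
definition otherwise. The agreement persists on $B(z',2.9r_{k'})$.

Now suppose that distinct sites $P$ and $P'=(k',z')$ are both
exceptional for $E$, the level of $P$ being at most $k'$. Neither
function vanishes on $E$. By the first statement and the separation of
$Z_{k'}$, their levels differ. By the first statement again,
$E\subset B(z',2.1r_{k'})$. The previous paragraph then shows that $P$
is not exceptional, a contradiction.
\end{proof}

Every site is accepted in some round. Indeed, suppose that a site $Q$
of level $k$ is rejected $m$ times. By Lemma \ref{L:Pigeon} there are
$i<j$ and $a\in\R$ with $|g_Q^j-g_Q^i-a|\le r_k/3$ on $B_Q$. By
\eqref{E:Reject}, $f_Q^i+a$ was then a template at $Q$ in round $j$,
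so $Q$ would have been accepted.

Thus $\varphi_P=\varphi_P^n$ is defined for every site $P$. It is
$K$-Lipschitz and satisfies (i) by Lemmas \ref{L:One} and
\ref{L:Unique}. If $\diam E\le r_k$, Lemma \ref{L:Unique} gives
\[\dim V_j(k)|_E\le\dim V_{j-1}(k)|_E+1\qquad(1\le j\le m),\]
and (ii) follows. \hfill$\Box$

\section{Proof of Proposition \ref{P:Tree}}

Choose $\alpha$ with $\max\{\frac1q,\frac13\}<\alpha<\frac1p$, and
then $\kappa\ge2$ with $\frac1\kappa<\alpha$ and
$\frac3\kappa<1-\alpha$. In this section $C$ denotes constants
depending only on $m,p,q$, and $\ep_i$ are independent random signs.

An {\it $h$-atom} is a sum of at most $2^h$ vectors $x_s\in W_s$ with
$\|x_s\|_\infty\le1$, the segments $s$ being disjoint. Let $N_h$ be
the norm whose unit ball is the convex hull of the $h$-atoms. We let
$Y$ be $\R^{\T\setminus\{o\}}$ with the norm
\[\|x\|=\inf\Big\{\Big(\sum_{h\ge0}4^{\alpha h}N_h(x_h)^2\Big)^{1/2}:\
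x=\sum_{h\ge0}x_h\ \hbox{(a finite sum)}\Big\}.\]
Since $N_h\ge\|\cdot\|_\infty$ and $\sum_h4^{-\alpha h}\le4$, we have
$\|x\|_\infty\le2\|x\|$. For $x\in W_s$ we have
$\|x\|\le N_0(x)\le\|x\|_\infty$. It remains to estimate the type $p$
constant of $Y$ and the type $q/(q-1)$ constant of $Y^*$, since the
latter bounds the cotype $q$ constant of $Y$.

We use two standard facts. By John's theorem and the Khintchine-Kahane
inequality, vectors in a normed space of dimension at most $m$ satisfy
\begin{equation}\label{E:Khin}
\Big(\mathbb E\Big\|\sum_i\ep_iu_i\Big\|^\kappa\Big)^{1/\kappa}
\le C\Big(\sum_i\|u_i\|^t\Big)^{1/t}\qquad(1\le t\le2).
\end{equation}
The second fact concerns trees.

\begin{lemma}\label{L:Hit}
If a family of nonempty connected subsets of $\T$ has at most $N$
pairwise disjoint members, then some set of at most $N$ vertices meets
all its members. In particular, for a measure $\mu$ on $\T$ and
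$\eta>0$, one can remove at most $\mu(\T)/\eta$ vertices so that each
remaining component has measure at most $\eta$.
\end{lemma}

\begin{proof}
Select a member whose smallest vertex is farthest from the root. Each
member which meets it contains that vertex. Mark the vertex, discard
the members containing it, and repeat. The selected members are
disjoint. For the second statement use the connected sets of measure
greater than $\eta$.
\end{proof}

\subsection*{Type of $Y$}

We claim that there is $\delta>0$, depending only on $p$ and $q$, with
the following property. If $\sum_iN_j(x_i)^p=1$, then
$\sum_i\ep_ix_i=\sum_hy_h$ for random vectors $y_h$ satisfying
\begin{equation}\label{E:Diag}
2^{\alpha h}\|N_h(y_h)\|_{L_2}\le C\,2^{-\delta|h-j|}\,2^{\alpha j}.
\end{equation}

Put $a_i=N_j(x_i)$ and omit the zero vectors. Decompositions can be
averaged, so we may assume that each $x_i/a_i$ is a $j$-atom. Let
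$\mu$ be the measure obtained by placing mass $a_i^p$ at both ends of
each segment of $x_i$, for every $i$. Then $\mu(\T)\le2^{j+1}$. By
Lemma \ref{L:Hit} there are sets $T_0\subset T_1\subset\cdots$ with
$|T_l|\le2^{j+l+4}$, such that each component of $\T\setminus T_l$ has
measure at most $2^{-l}$. Within this bound we may also arrange that
$T_l$ contains $o$ and is closed under taking last common ancestors,
since this closure at most doubles the size of a set.

Let $\mathcal S_l$ consist of the segments $(B,B']$, where
$B'\in T_l\setminus\{o\}$ and $B$ is its nearest proper ancestor in
$T_l$. They are disjoint by the closure property. For a segment
$s=(A,R]$ of $x_i$, let $s_l$ be the union of the members of
$\mathcal S_l$ contained in $s$, and let $s_{-1}=\emptyset$. Thus
$s_l$ runs from the first to the last vertex of $T_l$ on the path
$[A,R]$. The sets $s_l$ increase, and $s_l=s$ for large $l$ because
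$A$ and $R$ have positive measure.

We say that $i$ {\it uses} $\sigma\in\mathcal S_l$ at stage $l$ if
$\sigma\subset s_l\setminus s_{l-1}$ for a segment $s$ of $x_i$. Let
$y_{l,\sigma}\in W_\sigma$ be the sum of $\ep_ix_i|_\sigma$ over these
$i$. Then
\[\sum_i\ep_ix_i=\sum_{l\ge0}\ \sum_{\sigma\in\mathcal S_l}y_{l,\sigma}.\]
Let $l\ge1$ and $\sigma=(B,B']\subset s_l\setminus s_{l-1}$. One of
the paths $[A,B]$ and $[B',R]$ misses $T_{l-1}$. So an end of $s$ lies
in a component of $\T\setminus T_{l-1}$ which contains $B$ or $B'$.
Therefore the sum of $a_i^p$ over the $i$ which use $\sigma$ at stage
$l$ is at most $4\cdot2^{-l}$. This is also true for $l=0$. By
\eqref{E:Khin}, the random variable
$H_l=(\sum_{\sigma\in\mathcal S_l}\|y_{l,\sigma}\|_\infty^\kappa)^{1/\kappa}$
satisfies
\[\|H_l\|_{L_\kappa}\le C\,2^{(j+l)/\kappa}\,2^{-l/p}.\]

For each $l$ arrange the vectors $y_{l,\sigma}$ in decreasing order of
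their sup-norms. The sum of those in positions from $2^h$ to
$2^{h+1}-1$ has $N_h$-norm at most $2^{-h/\kappa}H_l$, and it is zero
if $h>j+l+4$. Let $y_h$ be the total of these sums over $l$. Then
\[\|N_h(y_h)\|_{L_2}\le C\,2^{(j-h)/\kappa}
\sum_{l\ge\max\{0,h-j-4\}}2^{-l(1/p-1/\kappa)}.\]
This is at most $C2^{(j-h)/\kappa}$ for $h\le j$, and at most
$C2^{-(h-j)/p}$ for $h>j$. We get \eqref{E:Diag} with
$\delta=\min\{\alpha-\frac1\kappa,\frac1p-\alpha\}$.

Now take arbitrary vectors with representations $x_i=\sum_jx_{ij}$,
and put $b_j=2^{\alpha j}(\sum_iN_j(x_{ij})^p)^{1/p}$. Apply
\eqref{E:Diag} for each $j$ and add the decompositions. The
inequalities of Young and Minkowski (recall that $p\le2$) give
\[\Big(\mathbb E\Big\|\sum_i\ep_ix_i\Big\|^2\Big)^{1/2}
\le C\Big(\sum_jb_j^2\Big)^{1/2}
\le C\Big(\sum_i\Big(\sum_j4^{\alpha j}N_j(x_{ij})^2\Big)^{p/2}\Big)^{1/p}.\]
Taking the infimum over representations gives the type $p$ inequality.

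\subsection*{Type of $Y^*$}

For $\zeta\in Y^*$ let $|\zeta|_s$ be the norm of its restriction to
$(W_s,\|\cdot\|_\infty)$. This quantity is subadditive when $s$ is
split into smaller segments. The dual norms are
\[N_h^*(\zeta)=\max\sum_{s\in\mathcal S}|\zeta|_s,\qquad
\|\zeta\|^2=\sum_{h\ge0}4^{-\alpha h}N_h^*(\zeta)^2,\]
where $\mathcal S$ runs over families of at most $2^h$ disjoint
segments.

Let $t=q/(q-1)\le2$. Take finitely many $\zeta_i\in Y^*$ with
$\sum_i\|\zeta_i\|^t=1$, and put
\[S=\sum_i\ep_i\zeta_i,\qquad\omega(s)=\sum_i|\zeta_i|_s^t,\qquad
\gamma_h=2^{-\alpha h}\Big(\sum_iN_h^*(\zeta_i)^t\Big)^{1/t}.\]
Minkowski's inequality gives $\sum_h\gamma_h^2\le1$. By
\eqref{E:Khin}, the $L_\kappa$-norm of $|S|_s$ is at most
$C\omega(s)^{1/t}$.

Define $\lambda_l\ge0$ by letting $2^l\lambda_l^t$ be the largest sum
of $\omega(s)$ over at most $2^l$ disjoint segments. In a disjoint
family, the $2^h$-th largest of the numbers $|\zeta_i|_s$ is at most
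$2^{-h}N_h^*(\zeta_i)$. Hence
$2^l\lambda_l^t\le\sum_{h\le l}2^h(2^{-(1-\alpha)h}\gamma_h)^t$, and so
\[2^{(1-\alpha)l}\lambda_l\le\sum_{h\le l}2^{-(l-h)(\alpha-1/q)}\gamma_h.\]
By Young's inequality,
\begin{equation}\label{E:Lambda}
\sum_l\big(2^{(1-\alpha)l}\lambda_l\big)^2\le C.
\end{equation}
There are fewer than $2^l$ disjoint segments with
$\omega(s)>\lambda_l^t$. Lemma \ref{L:Hit} therefore gives sets
$G_0\subset G_1\subset\cdots$ with $|G_l|\le2^{l+1}$, such that
$\omega(s)\le\lambda_l^t$ whenever $s$ misses $G_l$.

Fix $j$. Apply Lemma \ref{L:Hit} with $\eta=1$ to the measure
$U\mapsto\sum_{l>j}4^{j-l}|U\cap G_l|$, and add $G_j$ to the resulting
set. We get $T\supset G_j$ with $|T|\le2^{j+2}$, such that each
component of $\T\setminus T$ contains at most $4^{l-j}$ vertices of
$G_l$, for every $l>j$. Let $\mathcal C_l$ consist of the segments
which miss $G_{l-1}$ and have the form $[B,B']$, $[B,B')$ or $(B,B']$,
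with $B,B'\in G_l$ in the same component of $\T\setminus T$. Then
$|\mathcal C_l|\le6\cdot8^{l-j}2^j$.

Take at most $2^j$ disjoint segments and remove the vertices of $T$
from them. At most $5\cdot2^j$ disjoint segments remain. For each such
segment $s$, let $s^l$ be the smallest segment containing $s\cap G_l$,
or the empty set if $s\cap G_l=\emptyset$. Then $s^j=\emptyset$, and
for $l>j$ the set $s^l\setminus s^{l-1}$ is a union of at most two
disjoint members of $\mathcal C_l$. Since $\T$ is finite and
$\lambda_l\to0$, the function $\omega$ vanishes on the pieces of
$s\setminus s^l$ for large $l$. By subadditivity and H\"older's
inequality,
\[N_j^*(S)\le\sum_{Q\in T\setminus\{o\}}|S|_{\{Q\}}
+\sum_{l>j}(10\cdot2^j)^{1-1/\kappa}
\Big(\sum_{s\in\mathcal C_l}|S|_s^\kappa\Big)^{1/\kappa}.\]
The sets $T$ and $\mathcal C_l$ do not depend on the signs. The first
sum has $L_\kappa$-norm at most
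$C\sum_Q\omega(\{Q\})^{1/t}\le C2^j\lambda_j$. The $l$-th term of the
second has $L_\kappa$-norm at most
$C2^j8^{(l-j)/\kappa}\lambda_{l-1}$. Thus
\[2^{-\alpha j}\|N_j^*(S)\|_{L_2}\le
C\sum_{l\ge j}2^{-(l-j)(1-\alpha-3/\kappa)}\,2^{(1-\alpha)l}\lambda_l.\]
Young's inequality and \eqref{E:Lambda} give $\mathbb E\|S\|^2\le C$.
\hfill$\Box$

\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

First let $M$ be finite. Take $m,K,\tau_0$ from Theorem \ref{T:Bumps}
and fix an integer $\ell$, depending only on $D$, with
$\tau=2^{-\ell}\le\tau_0$. Consider scales $r_k=r_0\tau^k$ and maximal
$100r_k$-separated sets $Z_k$, $1\le k\le n$, where $100r_n$ is less
than all nonzero distances in $M$. Then $Z_n=M$.

We make the sites into a tree $\T$. The sites of level $1$ are the
children of an extra root $o$. For $k>1$ the parent of $(k,z)$ is
$(k-1,z')$, where $z'$ is a point of $Z_{k-1}$ nearest to $z$. The
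{\it branch} of $x\in M$ is the path from $o$ to $(n,x)$. For
$z\in Z_k$ we have
\begin{equation}\label{E:Branch}
d(x,z)\le10r_k\ \Longrightarrow\ (k,z)\hbox{ is on the branch of }x
\ \Longrightarrow\ d(x,z)\le101r_k.
\end{equation}
The second implication follows by summing a geometric series. The
first is clear for $k=n$. For $k<n$ it holds because the point of
level $k+1$ on the branch is within $11r_k$ of $z$.

Let $F(x)=(\varphi_Q(x))_{Q\in\T\setminus\{o\}}$, with the functions
of Theorem \ref{T:Bumps}. By (i) and \eqref{E:Branch}, $F(x)$ is
supported on the branch of $x$. For $R=(k,z)$ let $E_R$ be the set of
points whose branches pass through $R$. For $s=(A,R]$ put
\[W_s=\operatorname{span}\{F(x)|_s:\ x\in E_R\}.\]
Since $\diam E_R\le202r_k\le r_{k-1}$, property (ii) shows that the
matrix $(\varphi_Q(x))_{Q\in s,\,x\in E_R}$ has rank at most $m+2$.
The sets $E_R$ decrease along the tree, $z\in E_R$, and
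$\varphi_R(z)\ne0$. So $(W_s)$ is a system of rank $m+2$. We use the
norm given by Proposition \ref{P:Tree}.

Let $x\ne y$, and let $R$ be the last common vertex of their branches.
If $R\ne o$, the restriction of $F(x)-F(y)$ to $(o,R]$ belongs to
$W_{(o,R]}$, so its norm is at most $Kd(x,y)$. Suppose that $Q=(k,z)$
lies beyond $R$ on the branch of $x$ and that $\varphi_Q(x)\ne0$. Then
$d(x,z)\le2r_k$, while $d(y,z)>10r_k$ by \eqref{E:Branch}. Hence
$r_k<d(x,y)/8$. As $|\varphi_Q|\le1.01r_k$ and unit vectors have norm
at most $1$, these coordinates contribute at most $d(x,y)/2$ in total.
The same holds for the branch of $y$. Therefore
\begin{equation}\label{E:Upper}
\|F(x)-F(y)\|\le(K+1)\,d(x,y).
\end{equation}

On the other hand, suppose that
\begin{equation}\label{E:Seen}
2r_k<d(x,y)\le4r_k\ \hbox{ and }\ d(x,z)\le r_k/2\quad
\hbox{for some site }Q=(k,z).
\end{equation}
Then (i) gives $\varphi_Q(x)-\varphi_Q(y)\ge0.48r_k$, and so
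\begin{equation}\label{E:Lower}
\|F(x)-F(y)\|\ge d(x,y)/20.
\end{equation}

A bounded number of such maps suffices to obtain \eqref{E:Seen} for
all pairs. For each integer power $r$ of $2$, take a maximal
$r/2$-separated subset of $M$. A ball of radius $100r$ contains at
most $D^9$ of its points. So it can be coloured with $D^9$ colours in
such a way that each colour class is $100r$-separated. Extend each
class to a maximal $100r$-separated set. For each colour and each
residue of $\log_2r$ modulo $\ell$, apply the construction above to a
sufficiently long run of the corresponding scales. Every pair
$x\ne y$ satisfies \eqref{E:Seen} for at least one of these $\ell D^9$
maps. By \eqref{E:Upper} and \eqref{E:Lower}, their $\ell_2$-direct
sum $F_M$ satisfies
\[\frac1{20}\,d(x,y)\le\|F_M(x)-F_M(y)\|\le(K+1)\sqrt{\ell D^9}\,d(x,y).\]
Bounds on type $p$ and cotype $q$ constants pass to $\ell_2$-sums. So
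these constants for the target $Y_M$ of $F_M$ are bounded in terms of
$D,p,q$.

It remains to pass to infinite spaces. Let $X_0$ be the $\ell_2$-sum
of the spaces $Y_M$, constructed with $D^2$ in place of $D$, over all
isometry types of finite $D^2$-doubling spaces. Let $X$ be an
ultrapower of $X_0$ with respect to a free ultrafilter on $\mathbb N$.
Then $X$ has type $p$ and cotype $q$.

Any $D$-doubling space $M$ is separable, and its subsets are
$D^2$-doubling. Choose finite sets $M_1\subset M_2\subset\cdots$ with
dense union, and a point $x_0\in M_1$. The sequences
$(F_{M_i}(x)-F_{M_i}(x_0))_i$, with undefined terms replaced by $0$,
define a map of $\bigcup_iM_i$ into $X$. It satisfies the same
two-sided estimate as the maps $F_{M_i}$, and it extends to $M$ by
continuity. \hfill$\Box$

\end{document}
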